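# Convergence of genus $g$ Zhu recursion for all unitary vertex operator algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tuite and Welby proved genus $g$ Zhu recursion as an identity of formal series. We prove that for every unitary vertex operator algebra of CFT type these series converge on the whole Schottky parameter space, and that the recursion is an identity of meromorphic forms. We assume no cofiniteness, rationality, finite generation or associated conformal net. The proof also shows that every such algebra satisfies polynomial energy bounds and has a convergent character. We give a version for modules, and show that convergence can fail without unitarity.

## 1. Introduction

### 1.1 The formal recursion

Let $V=\bigoplus_{n\ge0}V_n$ be a simple self-dual vertex operator algebra (VOA) of CFT type, so that $V_0=\mathbb C\mathbf 1$ and $\dim V_n<\infty$. Write $Z^{(0)}(v_1,z_1;\dots;v_p,z_p)$ for its rational genus zero correlation functions.

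For $a=\pm1,\dots,\pm g$, let $\Delta_a$ be the closed disc with centre $w_a$ and radius $|\rho_a|^{1/2}$, where $\rho_{-a}=\rho_a\ne0$. The Schottky parameter space $\mathfrak C_g$ is the set of $(\boldsymbol w,\boldsymbol\rho)$ for which these discs are disjoint. Removing their interiors and gluing the boundaries by $\gamma_a z=w_{-a}+\rho_a/(z-w_a)$ gives a Riemann surface of genus $g$. Its correlation functions are the series

$$Z(\boldsymbol v,\boldsymbol y)=\sum_{b_1,\dots,b_g}\ \prod_{a=1}^g\rho_a^{\operatorname{wt}b_a}\;Z^{(0)}(\boldsymbol v,\boldsymbol y;b_1,w_1;\bar b_1,w_{-1};\dots;b_g,w_g;\bar b_g,w_{-g}).\tag{1}$$

Each $b_a$ runs over a homogeneous basis of $V$, and $\bar b_a$ is the dual vector for the invariant bilinear form $\langle\cdot,\cdot\rangle$.

For $u$ quasiprimary of weight $N\ge1$, Tuite and Welby [TW, Theorem 4.2] prove the formal identity

$$Z(u,x;\boldsymbol v,\boldsymbol y)=\sum_{a=1}^g\sum_{\ell=0}^{2N-2}\Theta^\ell_{N,a}(x)X_a^\ell+\sum_i\sum_{j\ge0}\Psi_N^{(0,j)}(x,y_i)\,Z(\dots;u(j)v_i,y_i;\dots).\tag{2}$$

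We suppress differentials. Here $\Psi_N$ is the Bers quasiform, or the normalised differential of the third kind if $N=1$, and the $\Theta^\ell_{N,a}$ are the associated holomorphic $N$-forms. The formal residue $X_a^j$ is (1) with $u(j)$ applied to the vector at $w_a$. Theorem 5.2 of [TW] is the same identity for modules and intertwining operators.

### 1.2 Previous results

Gui [G] proved convergence of sewing for $C_2$-cofinite VOAs, and Gui and Zhang [GZ] extended it to higher genus pseudo-traces. Carpi and Codogni [CC] use convergence of sewing to obtain Teichmüller modular forms from holomorphic VOAs. Outside the $C_2$-cofinite class, Tuite [T] treated the Heisenberg VOA by explicit calculation.

For unitary VOAs that come from a conformal net, Henriques and Tener proved that the genus zero amplitudes are bounded and the character converges [HT2], and that polynomial energy bounds hold [HT3]. Every strongly rational unitary VOA is energy-bounded and comes from a net [O]. That every unitary VOA comes from a net is a conjecture of Carpi, Kawahigashi, Longo and Weiner [CKLW]. We neither use nor prove that conjecture.

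### 1.3 New results

In the unitary case we take the bases in (1) to be orthonormal.

**Theorem A.** *Let $V$ be any unitary VOA of CFT type, and let $g\ge1$.*

1. *The series (1) converges absolutely and locally uniformly for all $(\boldsymbol w,\boldsymbol\rho)\in\mathfrak C_g$ and all distinct $y_i\in\mathbb C\setminus\bigcup_a\Delta_a$.*
2. *For $u$ quasiprimary of weight $N\geq1$, $Z(u,x;\boldsymbol v,\boldsymbol y)\,dx^N$ extends to a meromorphic $N$-form on the genus $g$ surface, with poles only at the $y_i$. The formal residues converge, and*
$$X_a^j=\frac1{2\pi i}\oint_{\partial\Delta_a}(x-w_a)^jZ(u,x;\boldsymbol v,\boldsymbol y)\,dx\qquad(j\in\mathbb Z).$$
3. *For $g\ge2$, (2) is an identity of meromorphic forms.*

In the module version of (1), $b_a$ runs over a basis of a module $W_a$, and $\bar b_a$ over the dual basis of the contragredient $W_a'$. The function $Z^{(0)}$ is replaced by a product of intertwining operators

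$$\langle\mathbf 1,\mathcal Y_1(\xi_1,z_1)\cdots\mathcal Y_p(\xi_p,z_p)\mathbf 1\rangle,\qquad \boldsymbol z=(y_1,\dots,y_n,w_1,w_{-1},\dots,w_g,w_{-g}).\tag{3}$$

Branches of non-integral powers are fixed locally.

**Theorem B.** *Let $V$ be as in Theorem A. Suppose that all modules in (3) are irreducible and unitary, that each $\mathcal Y_i$ has $V$ among its three modules, and that $\operatorname{tr}_{W_a}t^{L_0}<\infty$ for $0<t<1$. Then the conclusions of Theorem A hold for the module series wherever $y_1,\dots,y_n,\Delta_1,\Delta_{-1},\dots,\Delta_{-g},0$ are separated, in this order from the outside inwards, by circles centred at $0$.*

This covers the channel $\beta_2=\beta_4=\dots=0$ of [TW]. We make no claim for intertwining operators among three non-vacuum modules.

Both theorems rest on the following genus zero estimates. The notation in (iii) is defined in Section 2.

**Theorem C.** *Let $V$ be any unitary VOA of CFT type.*

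*(i) Every irreducible unitary module $W=\bigoplus_{n\geq0}W(n)$, including $V$, satisfies polynomial energy bounds. More precisely, there are constants $A,\beta$ such that*
$$|(\xi'|Y(c,1)\xi)|\le A\,(n+n'+2)^{\beta k}$$
*for all unit vectors $c\in V_k$, $\xi\in W(n)$ and $\xi'\in W(n')$.*

*(ii) $\sum_n(\dim V_n)t^n<\infty$ for $0<t<1$.*

*(iii) For disjoint discs $f_1,\dots,f_p$ in the sphere, the amplitude $\langle f_1,v_1;\dots;f_p,v_p\rangle$ is a bounded functional on $V^{\otimes p}$ for the Hilbert tensor norm.*

To our knowledge, none of these statements was known for general unitary VOAs. The last theorem shows that the unitarity hypothesis cannot simply be deleted.

**Theorem D.** *For a dense set of irrational $c<1$, the Virasoro VOA of central charge $c$ satisfies the hypotheses of [TW, Theorem 4.2], but for every $g\ge2$ its partition function, as a power series in $\boldsymbol\rho$, diverges on a dense subset of $\mathfrak C_g$.*

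### 1.4 Method

Virasoro symmetry bounds the norm of a state in the unit disc by its norm in any smaller Jordan domain containing the insertions. We take the smaller domain to be a dumbbell with a thin neck. The squared norm then expands in the states passing through the neck, with an arbitrarily small parameter. This bounds structure constants at weight $n$ by those at weight $n/4$, and gives exponential bounds. Further use of the expansion and the dumbbell gives Theorem C.

The use of positivity and crossing to control heavy states by light ones is inspired by the conformal bootstrap, in particular [HKS] and [MSZ]. That Virasoro symmetry alone can force such regularity is suggested by the split property theorem of [MTW].

## 2. Preliminaries

Until Section 7, $V$ is unitary [CKLW]. It has an inner product $(\cdot|\cdot)$, antilinear in the first variable, with $\|\mathbf 1\|=1$. It also has an antiunitary involutive automorphism $\theta$ with $\langle u,v\rangle=(\theta u|v)$. Fix an orthonormal basis $B_k$ of $V_k$ consisting of $\theta$-fixed vectors. It is its own dual basis.

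Let $W=\bigoplus_{n\ge0}W(n)$ be an irreducible unitary module, possibly $V$, with lowest weight $h\ge0$. As in [TW], each $W(n)$ is finite-dimensional. Put $D=L_0-h$ and $W_{\le n}=\bigoplus_{j\le n}W(j)$. Tensor products carry the Hilbert tensor norm. The letter $C$ denotes constants $\ge1$ that depend only on $V$ and $W$.

### 2.1 Changes of coordinate

A *chart* is a germ $f$ at $0$ of a univalent map into the sphere, and $f(0)$ is its *centre*. A *disc* is a map univalent near the closed unit disc $\overline{\mathbb D}$. Disjointness and containment of discs refer to the images of $\overline{\mathbb D}$. Put $\iota(t)=1/t$.

The group of charts with centre $0$ has a representation $R$ on $W$, preserving each $W_{\le n}$, with
$$R(\lambda t)=\lambda^D,\qquad R(t+\epsilon t^{n+1})=1+\epsilon L_n+O(\epsilon^2)\quad(n\ge1).$$
In particular $R(t/(1-\zeta t))=e^{\zeta L_1}$. For charts with finite centres, put
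$$R(f)=R(f-f(0)),\qquad Y[f,v]=Y(R(f)v,f(0)),$$
$$\langle f_1,v_1;\dots;f_p,v_p\rangle=Z^{(0)}(R(f_1)v_1,f_1(0);\dots;R(f_p)v_p,f_p(0)).$$

We use four standard facts [FHL, H, FBZ].

**(F1) Huang's formula.** If $F(0)=0$, then $R(F)Y[f,v]=Y[F\circ f,v]R(F)$, as Laurent series in the centre of $f$.

**(F2) Unitarity.** $(\xi'|Y[f,v]\xi)=(Y[f^*,\theta v]\xi'|\xi)$, where $f^*(t)=1/\overline{f(\bar t)}$. For $f(t)=z+t$ this is the definition of a unitary module.

**(F3) Möbius invariance.** The amplitude is symmetric in the pairs $(f_i,v_i)$, and is unchanged under $f_i\mapsto\gamma\circ f_i$ for a Möbius map $\gamma$. This defines it when $f_1(0)=\infty$. It is then the rational function $\langle R(1/f_1)v_1,Y[f_2,v_2]\cdots Y[f_p,v_p]\mathbf 1\rangle$.

**(F4) Operator product expansion.** Inside a correlation function, and for $f(0),\tilde f(0)$ near $0$,
$$Y[F\circ f,v]\,Y[F\circ\tilde f,\tilde v]=\sum_{k\ge0}Y\big[F,\pi_k\big(Y[f,v]Y[\tilde f,\tilde v]\mathbf 1\big)\big].$$
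Here $\pi_k$ projects onto $V_k$, and each term is read as a rational function of the two centres. The sum is the Taylor expansion in these centres once the pole on the diagonal is cleared. This is associativity combined with (F1).

### 2.2 Bounds on changes of coordinate

**Lemma 1.** *On $W_{\le n}$ we have $\|L_1^j/j!\|\le(1+2h)^{j/2}\binom nj$. Hence $\|R(f)^{\pm1}\|\le C^n$ on $W_{\le n}$, uniformly for $f$ in any fixed compact set of Möbius maps with finite centre. On $V_{\le n}$ we have $\|e^{\zeta L_1}\|\le(1+|\zeta|)^n$.*

*Proof.* Let $\lambda_n$ be the norm of $L_1$ on $W(n)$. The relations $L_1^*=L_{-1}$ and $[L_1,L_{-1}]=2L_0$ give $\lambda_{n+1}^2\le\lambda_n^2+2(h+n)$. Since $\lambda_0=0$, we get $\lambda_n^2\le(1+2h)n^2$. This proves the first bound. The others follow, since $R(f)$ has the form $\lambda^De^{\zeta L_1}$. ∎

The next lemma is a quantitative form of the boundedness of annulus operators, due to Neretin [N]; see also [HT1]. We use the following known fact [GW, FH]. If $\sum\phi_ne^{in\vartheta}$ is smooth and strictly positive, then $\sum\phi_nL_n$ is bounded below in any unitary positive energy Virasoro representation. Indeed, a circle diffeomorphism conjugates it to a positive multiple of $L_0$ plus a constant.

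**Lemma 2.** *For $s>1$ there is $\kappa=\kappa(s,W)\ge0$ such that every univalent $f:s\mathbb D\to s\mathbb D$ with $f(0)=0$ satisfies $\|R(f)\|\le|f'(0)|^{-\kappa}$ on $W$.*

*Proof.* Apply the quoted fact to the Poisson kernel, and conjugate by rotations. This gives $\kappa\geq 0$ such that, for $|\zeta|=1$ and $\xi\in W$,
$$\operatorname{Re}(\xi|G_\zeta\xi)\ge-\kappa\|\xi\|^2,\qquad G_\zeta=D+2\sum_{n\ge1}(\zeta/s)^nL_n.$$

Rotations act unitarily, so assume $f'(0)>0$. By Löwner's theorem on bounded slit maps [L], $f$ is a locally uniform limit of maps $\varphi_T$, where
$$\varphi_0=\mathrm{id},\qquad\partial_\tau\varphi_\tau=-\varphi_\tau\,\frac{s+\zeta(\tau)\varphi_\tau}{s-\zeta(\tau)\varphi_\tau},$$
and $\zeta(\tau)$ is piecewise continuous and unimodular. Here $\varphi_T'(0)=e^{-T}$.

On the finite-dimensional space $W_{\le n}$ we have $\partial_\tau R(\varphi_\tau)=-G_{\zeta(\tau)}R(\varphi_\tau)$. Gronwall's inequality gives $\|R(\varphi_T)\|\le e^{\kappa T}$. On $W_{\le n}$, $R(f)$ depends continuously on finitely many Taylor coefficients of $f$, so the bound passes to the limit. It is independent of $n$. ∎

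For $0<|z|<1$, the vector $Y(v,z)\xi$ lies in the Hilbert completion of $W$. Indeed, by (F2), its squared norm is the convergent expansion of a correlation function with insertions at $1/\bar z$ and $z$. For charts with $f_0(0)=0$ and $0<|f_1(0)|<1$, we can therefore define a Hilbert space valued map on $V\otimes W$ by
$$\Phi(f_1,f_0)(v\otimes\xi)=Y[f_1,v]R(f_0)\xi.$$

**Lemma 3.** *If $F$ is a disc in $\mathbb D$ with $F(0)=0$, then $R(F)$ is bounded and*
$$R(F)\Phi(f_1,f_0)=\Phi(F\circ f_1,F\circ f_0).$$

*Proof.* Lemma 2 applies with $s$ close to $1$. Apply both sides to $v\otimes\xi$, pair with a vector of $W$, and vary $z=f_1(0)$. Both results are holomorphic for $0<|z|<1$, and their Laurent series agree by (F1). ∎

## 3. Crossing and the dumbbell inequality

Let $\sigma(t)=(1-t)/(1+t)$, an involution. For $0<q<1$ put
$$x=\sigma(q),\qquad m_q(t)=\sigma(q\sigma(t))=\frac{x+t}{1+xt},\qquad Q_q(\eta)=\|\Phi(m_q,\mathrm{id})\eta\|^2\quad(\eta\in V\otimes W).$$
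Thus $m_q$ is an automorphism of $\mathbb D$, and $R(m_q)=(1-x^2)^De^{-xL_1}$.

**Lemma 4 (crossing).** *For $0<q<1$,*
$$Q_q(\eta)=\sum_{k\ge0}q^k(\eta|T_k\eta),\qquad T_k=\sum_{c\in B_k}Y[-\sigma,c]\otimes Y[\sigma,c].\tag{4}$$
*There is an absolute constant $d$ such that, for $\eta\in V_{\le n}\otimes W_{\le n}$, the function $(q-q^3)^{dn}Q_q(\eta)$ is a polynomial in $q$ of degree at most $4dn$.*

*Proof.* We have $m_q^*=1/m_q=m_{-q}$. By (F2), the sesquilinear form of $Q_q$, evaluated on $v'\otimes\xi'$ and $v\otimes\xi$, is
$$(\xi'|Y[m_{-q},\theta v']\,Y[m_q,v]\xi).\tag{5}$$

When all four vectors have degree at most $n$, the function
$$(z_1z_2(z_1-z_2))^{2n}\,(\xi'|Y(v',z_1)Y(v,z_2)\xi)$$
is a polynomial of degree at most $7n$. In (5) we have $z_1=1/x$ and $z_2=x$. The entries of $R(m_{\pm q})$ on $V_{\le n}$ are polynomials in $x^{\pm1}$ of degree at most $2n$. So (5) is rational in $x$, with poles only at $0,\pm1,\infty$, of order $O(n)$. Since $\sigma$ permutes these four points, the same holds in the variable $q$. This proves the second assertion.

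Now apply (F4) to $m_{\pm q}=\sigma\circ(\pm q\sigma)$. For small $q$, (5) equals
$$\sum_kq^k(\xi'|Y[\sigma,s_k]\xi),\qquad s_k=\pi_k\big(Y[-\sigma,\theta v']Y[\sigma,v]\mathbf 1\big).$$
We have $\sigma\circ\iota=-\sigma$ and $\sigma\circ(-\sigma)=\iota$. So for $c\in B_k$, (F3) with $\gamma=\sigma$ gives
$$\langle c,s_k\rangle=\langle\iota,c;-\sigma,\theta v';\sigma,v\rangle=\langle-\sigma,c;\iota,\theta v';\mathrm{id},v\rangle=(v'|Y[-\sigma,c]v).$$
This proves (4) for small $q$. There is no pole in $0<|q|<1$, so (4) holds for all $0<q<1$. ∎

We need one geometric construction. Join two disjoint discs by a smooth simple arc that meets them only at its ends, and call the union $\mathcal K$. Its complement in the sphere is simply connected. The level curves of a Riemann map of that complement bound analytic Jordan domains that decrease to $\mathcal K$. We call these domains *dumbbells*. Their Riemann maps are discs in our sense.

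**Lemma 5 (dumbbell inequality).** *Let $f_0,f_1$ be disjoint discs in $\mathbb D$ with $f_0(0)=0$. Let $0<r<1$ and $\mathbf r=r^D\otimes r^D$. There is a constant $B$ with the following property. For some sequence of values $q\to0$, there are numbers $A_q<\infty$ and operators $U_q$ such that*
$$\|\Phi(f_1,f_0)\,\mathbf r\eta\|^2\le A_q\,Q_q(\mathbf r\,U_q\eta)\qquad\text{for all }\eta\in V\otimes W.\tag{6}$$
*Each $U_q$ preserves every $V_{\le n}\otimes W_{\le n}$ and has norm at most $B$.*

*Proof.* Take dumbbells $\Omega$ around $f_0$ and $f_1$ with $\overline\Omega\subset\mathbb D$. Let $F:\mathbb D\to\Omega$ be the Riemann map with $F(0)=0$ and $x:=F^{-1}(f_1(0))>0$. Put $q=\sigma(x)$.

As $\Omega$ decreases to $\mathcal K$, we have $x\to1$, and so $q\to0$. Otherwise a subsequence of the maps $F$ would converge to a holomorphic map $\mathbb D\to\mathcal K$ taking both values $0$ and $f_1(0)$. Its image would be open and connected. This is impossible, since the two values lie in different components of the interior of $\mathcal K$.

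The maps $k_0=F^{-1}\circ f_0$ and $k_1=(F\circ m_q)^{-1}\circ f_1$ are univalent self-maps of $\mathbb D$ fixing $0$. Since $F$ and $F\circ m_q$ are bounded by $1$, we have $|k_i'(0)|\ge|f_i'(0)|$.

Put $\tilde k_i(t)=k_i(rt)/r$ and $U_q=R(\tilde k_1)\otimes R(\tilde k_0)$. Lemma 2 with $s=1/r$ bounds $\|U_q\|$ independently of $\Omega$. Since $R(k_i)r^D=r^DR(\tilde k_i)$, Lemma 3 gives
$$\Phi(f_1,f_0)\,\mathbf r=R(F)\,\Phi(m_q,\mathrm{id})\,\mathbf r\,U_q.$$
Take $A_q=\|R(F)\|^2$. ∎

We need no control of $A_q$ as $q\to0$. What matters is that it does not depend on the weight of $\eta$.

## 4. Exponential bounds

Define
$$\mu_W(k,n)=\sup|(\xi'|Y(c,1)\xi)|,$$
where the supremum is over unit vectors $c\in V_{\le k}$ and $\xi,\xi'\in W_{\le n}$.

We have $R(\sigma)=(-2)^De^{-L_1}$, which has norm at most $4^k$ on $V_{\le k}$. Also $Y[-\sigma,c]=(-1)^DY[\sigma,c](-1)^D$. So for the same vectors,
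$$|(\xi'|Y[\pm\sigma,c]\xi)|\le4^k\mu_W(k,n).\tag{7}$$

For $q\le1/4$, $x=\sigma(q)$ and $c\in V_{\le k}$, we also have
$$Y(c,1)=x^{-D}\,Y[m_q,c_q]\,x^D,\qquad c_q\in V_{\le k},\quad\|c_q\|\le q^{-k}\|c\|.\tag{8}$$
Here $c_q=e^{xL_1}\big(x/(1-x^2)\big)^Dc$. The bound follows from Lemma 1 and $x/(1-x^2)\le1/(4q)$.

**Proposition 6.** *There is $C$ such that $\dim V_{\le n}\le C^n$ and $\mu_W(k,n)\le C^{k+n}$ for all $k,n\geq0$.*

*Proof.* Let $E_W(n)$ be the squared norm of the map $v\otimes\xi\mapsto Y(v,\tfrac12)\xi$ on the finite-dimensional space $V_{\le n}\otimes W_{\le n}$. Then $1\le E_W(n)<\infty$ and $E_W(0)=1$. Put $l=\lfloor n/4\rfloor$.

**Step 1.** We show that
$$E_W(n)\le C^n\,\dim V_{\le l}\;\mu_V(l,n)\,\mu_W(l,n).\tag{9}$$

Let $\tau(k,n)$ be the supremum of $|(\eta|T_k\eta)|$ over unit vectors $\eta\in V_{\le n}\otimes W_{\le n}$. If $q\in[\frac13,\frac12]$, then $x\in[\frac13,\frac12]$, and
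$$Y(v,x)=(2x)^D\,Y\big((2x)^{-D}v,\tfrac12\big)\,(2x)^{-D}.$$
The leftmost factor is a contraction. By Lemma 1, $Q_q(\eta)\le C^nE_W(n)$ on this interval.

By Bernstein's lemma, the maximum of a polynomial of degree $M$ on the circle $|q|=\frac12$ is at most $C^M$ times its maximum on $[\frac13,\frac12]$. Apply this to the polynomial in Lemma 4, and then apply Cauchy's estimate to (4). This gives a constant $C_0$ with
$$\tau(k,n)\le2^kC_0^nE_W(n)\qquad\text{for all }k,n.\tag{10}$$

Next apply Lemma 5 with $f_1(t)=\frac12+\frac t8$, $f_0(t)=\frac t8$ and $r=\frac12$. For arbitrarily small $q$, and all $n$,
$$E_W(n)\le A_qB^2\,16^{4n}\sum_{k\ge0}q^k\tau(k,n).$$
Fix one such $q\le\frac14$ with $16^4C_0(2q)^{1/4}\le\frac12$. By (10), the terms with $k>n/4$ contribute at most $2A_qB^2\,2^{-n}E_W(n)$. For large $n$ this is at most $\frac12E_W(n)$, and can be absorbed into the left side.

By (7), the remaining terms satisfy
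$$\sum_{k\le l}\tau(k,n)\le16^l\,\dim V_{\le l}\;\mu_V(l,n)\,\mu_W(l,n).$$
This proves (9) for large $n$. Enlarging $C$ gives it for all $n$.

**Step 2.** Write $E=E_V$. We show that
$$\dim V_{\le l}\le C^lE(l),\tag{11}$$
$$\mu_V(k,n)\le C^{k+n}E(n)^{1/2}\qquad\text{for all }k,n,\tag{12}$$
$$\mu_V(l,n)^2\le C^nE(l)^{1/2}E(n)^{1/2}.\tag{13}$$

For (11), take $f_0(t)=t/(2+2t)$ and $f_1=f_0\circ\iota$, so that $f_1(0)=\frac12$. Put
$$\eta=\sum_{c\in B_0\cup\dots\cup B_l}R(f_1)c\otimes R(f_0)c.$$
Lemma 1 gives $\|\eta\|\le C^l(\dim V_{\le l})^{1/2}$. By (F3), $\langle f_1,c;f_0,c\rangle=\langle c,c\rangle=1$. So the image of $\eta$ under $v\otimes v'\mapsto Y(v,\frac12)v'$ has vacuum coefficient $\dim V_{\le l}$. Hence $\dim V_{\le l}\le E(l)^{1/2}\|\eta\|$, which gives (11).

For (12), apply (F3) with $\gamma(t)=t/(2t-2)$, which sends $1,\infty,0$ to $\infty,\frac12,0$. This gives
$$(v'|Y(c,1)v)=\big\langle R_1c,\;Y(R_2\theta v',\tfrac12)R_3v\big\rangle,$$
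where $R_1,R_2,R_3$ represent fixed Möbius maps. Now use Lemma 1.

For (13), let $c\in V_{\le l}$ and $v\in V_{\le n}$ be unit vectors. The sum $\sum_{e\in B_k}|(v|Y[\sigma,e]v)|^2$ is the squared norm of the linear functional $e\mapsto(v|Y[\sigma,e]v)$ on $V_k$. By (7) it is at most $16^k\mu_V(k,n)^2$, with no dimension factor. The same argument applies to $c$. So (4) and Cauchy–Schwarz give
$$Q_q(c\otimes v)\le\sum_{k\ge0}(16q)^k\mu_V(k,l)\,\mu_V(k,n).\tag{14}$$
For a fixed small $q$, (12) bounds the right side by $2C^nE(l)^{1/2}E(n)^{1/2}$. Now (8) gives (13) for $n\ge1$. The case $n=0$ is trivial.

**Step 3.** Combining (9), (11) and (13) gives $E(n)\le C^nE(l)^{3/2}E(n)^{1/2}$. So there is $C_1\ge1$ with
$$E(n)\le C_1^n\,E(\lfloor n/4\rfloor)^3.$$
By induction, $E(n)\le C_1^{4n}$. With (11) and (12), this proves the proposition for $W=V$.

For general $W$, the identity $Y(c,1)=2^DY(2^{-D}c,\frac12)2^{-D}$ gives
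$$\mu_W(n,n)\le2^nE_W(n)^{1/2}.$$
So (9) and the result for $V$ give $E_W(n)\le C^nE_W(n)^{1/2}$. Thus $E_W(n)$ and $\mu_W(n,n)$ grow at most exponentially. Since $\mu_W$ is increasing in both arguments, the proof is complete. ∎

## 5. Proof of Theorem C

### 5.1 Energy bounds

We improve exponential growth to polynomial growth by iteration. A different contracting estimate is used for this purpose in [CT] and [O].

**Proposition 7.** *There is $K$ such that, for all $j\ge0$ and all unit vectors $c\in V_{\le k}$, $\xi\in W(n)$ and $\xi'\in W(n')$,*
$$|(\xi'|Y(c,1)\xi)|\le2\,K^{(j+1)k}\,K^{(n+n')/2^j}.\tag{15}$$

*Proof.* Fix a constant $C$ for which Proposition 6 holds for both $V$ and $W$, and put $K=64C^{3/2}$. The case $j=0$ follows from Proposition 6.

Assume (15) for $j$. Put $q=1/(32CK^{j+1})$ and $x=\sigma(q)$. Argue as for (14), using Proposition 6 on the first tensor factor and (15) on the second. For a unit vector $v\in V_{\le k}$ this gives
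$$Q_q(v\otimes\xi)\le\sum_{i\ge0}(16q)^i\,C^{i+k}\cdot2K^{(j+1)i}K^{2n/2^j}=4\,C^kK^{2n/2^j}.$$
By (8),
$$|(\xi'|Y(c,1)\xi)|\le2\,\big(\tfrac12K^{j+2}\big)^k\,x^{n-n'}K^{n/2^j}.$$

We have $\log(1/x)\le3q\le2^{-j-1}\log K$. So if $n\le n'$, then
$$x^{n-n'}K^{n/2^j}\le K^{(n+n')/2^{j+1}}.$$
This proves (15) for $j+1$ when $n\le n'$, with a factor $2^{-k}$ to spare.

If $n>n'$, exchange $\xi$ and $\xi'$ using (F2). This replaces $c$ by $e^{L_1}(-1)^D\theta c$, whose norm is at most $2^k$. ∎

Take the least $j$ with $2^j\ge n+n'+1$. The right side of (15) is then at most
$$2K\,\big(4(n+n'+1)\big)^{k\log_2K}.$$
This proves Theorem C(i).

### 5.2 Bounded amplitudes

**Proposition 8.** *If $f_0,f_1$ are disjoint discs in $\mathbb D$ with $f_0(0)=0$, then $\Phi(f_1,f_0)$ is bounded on $V\otimes W$.*

*Proof.* Choose $r<1$ so that the maps $\hat f_i(t)=f_i(t/r)$ are still disjoint discs in $\mathbb D$. Then $\Phi(f_1,f_0)=\Phi(\hat f_1,\hat f_0)\mathbf r$.

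In (15), choose $j$ with $rK^{2^{-j}}<1$, and sum over $n$ and $n'$. This gives constants $A$ and $K_r$ such that, on both $V$ and $W$,
$$\|r^D\,Y[\pm\sigma,c]\,r^D\|\le AK_r^k\qquad(c\in B_k).$$
By (4),
$$Q_q(\mathbf r\eta)\le A^2\|\eta\|^2\sum_k(\dim V_k)(qK_r^2)^k.$$
By Proposition 6, the sum is finite for all small $q$. Apply Lemma 5 to $\hat f_0,\hat f_1$ with one such $q$. ∎

*Proof of Theorem C(iii).* By (F3) we may assume that all the discs lie in $\mathbb C$. We use induction on $p$.

For $p=1$, the amplitude is $(\mathbf 1|R(f_1)v)=(\mathbf 1|R(\lambda f_1)v)$ for any $\lambda\ne0$. Taking $\lambda$ small, it is bounded by Lemma 2.

For $p\ge2$, choose a dumbbell around $f_{p-1}$ and $f_p$ whose closure avoids the other discs. Let $F$ be a Riemann map onto it with $F(0)=f_p(0)$. Put $\Phi=\Phi(F^{-1}\circ f_{p-1},F^{-1}\circ f_p)$. Then
$$\langle f_1,v_1;\dots;f_p,v_p\rangle=\sum_k\big\langle f_1,v_1;\dots;f_{p-2},v_{p-2};F,\pi_k\Phi(v_{p-1}\otimes v_p)\big\rangle.$$
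To see this, vary the centre $z$ of the chart $F^{-1}\circ f_{p-1}$. The left side is holomorphic for $0<|z|<1$, and by (F4) the right side is its Laurent series.

So the $p$-point amplitude is a $(p-1)$-point amplitude composed with $1\otimes\Phi$. Both are bounded, by induction and Proposition 8. ∎

*Proof of Theorem C(ii).* This deduction follows [HT2]. For $0<r<1$, apply (iii) to the discs $1/(rt)$ and $rt$. The amplitude is $v\otimes v'\mapsto\langle r^Dv,r^Dv'\rangle$. Its squared norm is $\sum_n(\dim V_n)r^{4n}$, which is therefore finite. ∎

## 6. Convergence in genus $g$

### 6.1 Proof of Theorem A

Suppose the closed discs $|z-z_i|\le r_i$ are disjoint. We claim that, uniformly for $\boldsymbol z'$ near $\boldsymbol z$ and for unit vectors $v_i\in V_{n_i}$,
$$|Z^{(0)}(v_1,z_1';\dots;v_p,z_p')|\le A\prod_ir_i^{-n_i}.\tag{16}$$

Choose $s_i>r_i$ so that the discs of radii $s_i$ are still disjoint. Theorem C(iii) gives the bound $A'\prod s_i^{-n_i}$ at $\boldsymbol z'=\boldsymbol z$. By Lemma 1 and taking adjoints, $\|L_{-1}^jv_i/j!\|\le\binom{n_i+j}j$. For $|z_i'-z_i|\le\delta$, Taylor expansion therefore bounds the left side of (16) by
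$$A'\prod_i\sum_{j\ge0}\binom{n_i+j}{j}\delta^js_i^{-n_i-j}=A'\prod_is_i\,(s_i-\delta)^{-n_i-1}.$$
For small $\delta$ this proves (16).

**Convergence.** Suppose there are disjoint closed discs centred at the $w_a$, avoiding the $y_i$, with radii satisfying
$$r_ar_{-a}>|\rho_a|.\tag{17}$$
Add small discs around the $y_i$. By (16), the series (1) is dominated termwise, locally uniformly, by a constant multiple of
$$\prod_{a=1}^g\ \sum_{n\ge0}\dim V_n\left(\frac{|\rho_a|}{r_ar_{-a}}\right)^n.$$
This is finite by Theorem C(ii). Taking each $r_a$ slightly larger than $|\rho_a|^{1/2}$ proves part 1.

**The meromorphic form.** Put $H(x)=Z(u,x;\boldsymbol v,\boldsymbol y)$. For any one index $a$ and small $\epsilon>0$, condition (17) also allows
$$r_a=(1-\epsilon)|\rho_a|^{1/2},\qquad r_{-a}=(1+2\epsilon)|\rho_a|^{1/2}.$$
So the series for $H$ also converges absolutely and uniformly near each circle $\partial\Delta_a$.

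Each genus zero term is rational in $x$, has poles only at the other insertion points, and is $O(x^{-2N})$ at infinity. At an insertion point $z$, its coefficient of $(x-z)^{-j-1}$ is obtained by applying $u(j)$ to the vector at $z$.

Termwise integration now shows that $H(x)=O(x^{-2N})$ at infinity. It shows that the Laurent coefficients of $H$ at $y_i$ are $Z(\dots;u(j)v_i,y_i;\dots)$, which vanish for large $j$. It also shows that every $X_a^j$ converges absolutely and equals the stated contour integral. Thus, near $\partial\Delta_a$,
$$H(x)=\sum_{j\in\mathbb Z}X_a^j\,(x-w_a)^{-j-1}.$$

The transpose of $u(j)$ for $\langle\cdot,\cdot\rangle$ is $(-1)^Nu(2N-2-j)$. Moving $u(j)$ from $b_a$ to $\bar b_a$ in the sum over dual bases, as in [TW, Lemma 4.1], gives
$$X_a^j=(-1)^N\rho_a^{\,j+1-N}X_{-a}^{2N-2-j}\qquad(j\in\mathbb Z).$$
With $t=x-w_a$, it follows that near $\partial\Delta_a$,
$$H(\gamma_ax)\,\gamma_a'(x)^N=\sum_{i\in\mathbb Z}(-1)^NX_{-a}^i\,\rho_a^{N-i-1}t^{\,i+1-2N}=H(x).$$
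So $H(x)\,dx^N$ descends to the glued surface. This proves part 2.

**The recursion.** By [TW, Proposition 2.3(i)], every meromorphic $N$-form $H\,dx^N$ with poles only at the $y_i$ satisfies
$$H(x)=\sum_{a=1}^g\sum_{\ell=0}^{2N-2}\frac{\Theta_{N,a}^\ell(x)}{2\pi i}\oint_{\partial\Delta_a}(z-w_a)^\ell H(z)\,dz+\sum_i\sum_{j\ge0}\Psi_N^{(0,j)}(x,y_i)\operatorname*{Res}_{z=y_i}(z-y_i)^jH(z).$$
Substituting the coefficients just found gives (2). ∎

### 6.2 Proof of Theorem B

We first bound a single intertwining operator $\mathcal Y$ that has $V$ among its three modules. We claim that if $r>0$, $0<S'<|z|-r$ and $|z|+r<S$, then
$$\|S^{-D}\,\mathcal Y(r^D\xi,z)\,S'^D\|\le A\|\xi\|.\tag{18}$$

By the symmetries of fusion rules [FHL] and Schur's lemma, $\mathcal Y$ is a multiple of a module vertex operator, of the creation operator obtained from it by skew-symmetry, or of the adjoint of that creation operator. For $v\in V$, $\xi\in W$ and $\xi'\in W'$, the respective matrix elements are [TW, §5.1]
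$$\langle\xi',Y(v,z)\xi\rangle,\qquad\langle e^{zL_1}\xi',Y(v,-z)\xi\rangle,\qquad\langle e^{L_1/z}\xi',Y(v,-1/z)e^{zL_1}(-z^{-2})^{L_0}\xi\rangle.$$

After the scalings in (18) are inserted, each is a scalar multiple of
$$\langle R(1/f_\infty)\xi',\,Y[f_1,v]R(f_0)\xi\rangle,\qquad f_0(0)=0,\quad f_\infty(0)=\infty.\tag{19}$$
Here $f_\infty,f_1,f_0$ are, in some order, the images of the disjoint discs $S/t$, $z+rt$, $S't$ under one Möbius map. That map is $t$, $t-z$ or $1/t-1/z$, respectively.

The expression (19) is invariant under a common dilation of the three discs. So we may assume $f_\infty(t)=1/t-\zeta$. Then $f_0+\zeta$ and $f_1+\zeta$ are disjoint discs in $\mathbb D$, and $|\zeta|<1$. Put
$$m(t)=\frac{\zeta+t}{1+\bar\zeta t},\qquad\tilde f_i=m^{-1}\circ(f_i+\zeta),$$
$$U=e^{\zeta L_{-1}}R(m)=e^{\zeta L_{-1}}(1-|\zeta|^2)^De^{-\bar\zeta L_1}.$$
By the usual Gauss decomposition for $SU(1,1)$, $U$ is a scalar multiple of the unitary operator representing $m$. The argument of Lemma 3 shows that (19) equals $\langle\xi',U\Phi(\tilde f_1,\tilde f_0)(v\otimes\xi)\rangle$. Proposition 8 now gives (18).

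The bound (18) is locally uniform in $z$. Indeed, $\mathcal Y(\xi,\lambda z)=\lambda^{L_0}\mathcal Y(\lambda^{-L_0}\xi,z)\lambda^{-L_0}$, and for $\lambda$ near $1$ the extra factors are absorbed by a small change of the radii.

Now suppose the discs $|z-z_i|\le r_i$ are separated by concentric circles, in the order of (3). Apply (18) to each $\mathcal Y_i$, choosing $S_i'>S_{i+1}$. The sums over intermediate degrees in (3) are then dominated by geometric series. So (3) converges absolutely and satisfies (16), where $n_i$ is the degree of $\xi_i$. Convergence of the genus $g$ series follows as in §6.1, using the hypothesis on the characters of the $W_a$.

It remains to insert $u$. By the Jacobi identity (see [TW, Proposition 5.1]), the genus zero function with $u$ inserted at $x$ is the expansion of the rational function
$$\sum_i\sum_{j\ge0}(x-z_i)^{-j-1}\,Z^{(0)}(\dots;u(j)\xi_i,z_i;\dots).\tag{20}$$
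This function is $O(x^{-2N})$ at infinity, and its Laurent coefficients at $z_i$ are $Z^{(0)}(\dots;u(j)\xi_i,z_i;\dots)$ for all $j\in\mathbb Z$.

For a unit vector $\xi_i$, the vector $u(j)\xi_i$ has degree $n_i+N-j-1$. By Theorem C(i), its norm is bounded by a polynomial in $n_i$, uniformly in $j\ge0$. So (16) bounds (20) by $\prod r_i^{-n_i}$ times a polynomial in the $n_i$, locally uniformly where $|x-z_i|>r_i$ for all $i$.

Polynomial factors do not affect convergence under the strict inequalities (17). The rest of §6.1 therefore applies unchanged, with [TW, Lemma 5.2] in place of [TW, Lemma 4.1]. ∎

## 7. Proof of Theorem D

The divergence comes from small denominators. For related phenomena in instanton sums, see [LF].

Let $V^c$ be the universal Virasoro VOA of central charge $c$. We use the following facts, due to Feigin–Fuchs and Wang; see [W].

* The invariant form on $V^c$ is nondegenerate unless $c=c_{p,p'}=13-6(p/p'+p'/p)$ for coprime $p,p'\ge2$.
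* At $c_{p,p'}$, the radical of the form is generated by one singular vector $\chi_0$, of weight $M=(p-1)(p'-1)$.
* The weight-preserving mode of $\chi_0$ acts on a highest weight vector of weight $h$ by a scalar. This scalar vanishes only at the minimal model weights
$$h=\frac{(rp'-sp)^2-(p-p')^2}{4pp'},\qquad0<r<p,\quad0<s<p'.$$

In particular, for irrational $c$, the algebra $V^c$ is simple, self-dual and of strong CFT type. Let $z_n(c,\boldsymbol w)$ be the coefficient of $(\rho_1\rho_2)^n$ in its genus two partition function. It is a rational function of $c$ and $\boldsymbol w$.

**Lemma 9.** *For generic $\boldsymbol w$, the function $z_M(\cdot,\boldsymbol w)$ has a pole at $c_0=c_{p,p'}$.*

*Proof.* The minimal model weights are at most $(p-2)(p'-2)/4<M$. So the weight-preserving mode of $\chi_0$ acts on $\chi_0$ itself by a scalar $\lambda\ne0$.

Work over the ring $\mathcal O$ of rational functions of $c$ that are regular at $c_0$. At $c_0$ the radical is one-dimensional in weight $M$. So the weight $M$ space splits orthogonally as $\mathcal O\chi\oplus P$, where $\chi$ specialises to $\chi_0$ and the Gram matrix of $P$ is invertible over $\mathcal O$.

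Put $\nu=\langle\chi,\chi\rangle$. This is a nonzero element of $\mathcal O$ that vanishes at $c_0$. We have $\langle\chi,\cdot\rangle=\nu\phi$, where $\phi$ is the $\mathcal O$-valued functional giving the coefficient of $\chi$.

If a correlation function has $\chi$ inserted at $w$, apply (F3), which does not require unitarity, with $\gamma(t)=1/(t-w)$. The function takes the form $\langle\chi,\cdots\rangle$, so it is divisible by $\nu$. The dual vector of $\chi$ is $\nu^{-1}\chi$. Hence every term of $z_M$ is regular at $c_0$, except possibly
$$\nu^{-2}Z^{(0)}(\chi,w_1;\chi,w_{-1};\chi,w_2;\chi,w_{-2}).$$

Since $\chi_0$ is primary, the value of $\nu z_M$ at $c_0$ is a nonzero factor times
$$\phi\big(Y(\chi_0,t_1)Y(\chi_0,t_2)Y(\chi_0,t_3)\mathbf 1\big),$$
where $t_1,t_2,t_3$ are the images of $w_{-1},w_2,w_{-2}$ under $t\mapsto1/(t-w_1)$. This rational function is not identically zero. Indeed, at $t_3=0$ its coefficient of $(t_1t_2)^{-M}$ is $\lambda^2$. ∎

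Choose a countable dense set of configurations $\boldsymbol w$ that are generic for every pair $(p,p')$. Let $I$ be the Baire space of irrational numbers less than $1$. For each chosen $\boldsymbol w$ and each positive integer $K$, the set
$$\{c\in I:\ |z_n(c,\boldsymbol w)|>K^n\text{ for some }n\ge1\}$$
is open in $I$. It is dense by Lemma 9, because the numbers $c_{p,p'}$ are dense in $(-\infty,1)$.

By Baire's theorem, the intersection of these countably many sets is dense. For $c$ in the intersection and every chosen $\boldsymbol w$, the sequence $|z_n(c,\boldsymbol w)|^{1/n}$ is unbounded. So the terms $z_n(c,\boldsymbol w)(\rho_1\rho_2)^n$ are unbounded whenever $\rho_1\rho_2\ne0$.

For $g>2$, the same terms occur in the genus $g$ series, in degree zero in $\rho_3,\dots,\rho_g$. This proves Theorem D. ∎
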